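# Dimension-free bounds for discrete spherical maximal functions of every degree and every exponent $p>1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximal function of the averages over the lattice spheres $\{x\in\mathbb Z^d:|x_1|^k+\dots+|x_d|^k=n\}$ when $d$ is large. For $k=2$, Magyar, Stein and Wainger proved that it is bounded on $\ell^p$, $p<\infty$, exactly when $d\ge5$ and $p>d/(d-2)$. Hormozi, Niksiński and Wróbel recently obtained bounds independent of $d$ for $p\ge2$ and left the smaller exponents open. We prove a dimension-free bound in the whole range. More generally, for each $p>1$, a single constant $C_p$ bounds the norm for every degree $k\ge2$, once $d$ is large in terms of $k$ and $p$.

The proof applies to operators the saddle-point count of lattice points by the Jacobi $\theta$-function. It shows that spherical averages can be replaced, at all radii simultaneously, by averages against product measures restricted to a parity class.

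## 1. Introduction

Maximal inequalities are the main tool for proving almost everywhere convergence of averages. The usual proofs give constants that grow with the dimension. Stein and Strömberg [24] showed that, for Euclidean balls and spheres in $\mathbb R^d$, this growth is an artifact of the proof. On $\mathbb Z^d$ the question is harder, because rotations are unavailable and the points of a sphere are governed by arithmetic.

In fixed dimension, the discrete spherical maximal function was introduced by Magyar [14]. Its range of boundedness, $d\ge5$ and $p>d/(d-2)$, was found by Magyar, Stein and Wainger [15]. Spheres of degree $k\ge3$, which are the surfaces of Waring's problem, were studied in [1, 10], among other works.

The study of dimension-free bounds on $\mathbb Z^d$ began with Bourgain, Mirek, Stein and Wróbel [2, 3]. For Euclidean spheres and $p\ge2$, Mirek, Szarek and Wróbel [17] treated dyadic radii, and Niksiński and Wróbel [22] treated $n\le d^{1-\varepsilon}$. The closest work to ours is that of Hormozi, Niksiński and Wróbel [9]. They settled Stein's question on discrete Euclidean balls for all $p>1$ (see also Jin and Su [11]) and proved the dimension-free spherical inequality for $d\ge5$ and $p\ge2$. They approximate each average by discrete Gaussians, whose maximal function was bounded in [18], and sum the errors over $n\le d^4$. For larger radii they use an estimate of [17] that is available only for $p\ge2$, and they explicitly leave the case $p<2$ aside.

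Thus, although $d/(d-2)$ tends to $1$, the known dimension-free spherical theorems stop at $p=2$. For degrees $k\ge3$ we know of no dimension-free estimate for the full spherical maximal function at any finite exponent; partial results for balls are in [21]. We fill both gaps.

- For Euclidean spheres and each $p>1$, the norm is bounded uniformly over all $d\ge5$ with $p>d/(d-2)$. This range is the largest possible.
- For each $p>1$ there is $C_p$ such that, for every $k\ge2$, the norm is at most $C_p$ for all large $d$. The statement is false for $k=1$.
- The averages with $n\ge n_*$ differ from explicit product averages by a maximal operator of norm $O(1/\min(n_*,d))$. The order $1/n_*$ cannot be improved.

Our starting point is the method that Comminges and Dalalyan [5, Section 4], building on Mazo and Odlyzko [16], used to count lattice points in a problem of variable selection. The count is written as a Cauchy integral of the $d$th power of the $\theta$-function, over a circle through the saddle point. We write the averaging operator in the same way, as was done for its multiplier in [9, 11]. We then depart from those papers in two respects. Near the saddle point, the integrand is controlled pointwise by a maximal function over a complex sector. Away from it, the points of the circle are labeled in a way that does not depend on the radius, so that the supremum over all radii can be taken inside the integral.

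Section 2 fixes the notation and lists the results that we quote. Product measures are studied in Section 3, and lattice points are counted in Section 4. The main theorems are in Section 5. Section 6 shows that their assumptions are needed, and Section 7 contains some remarks. The longer proofs are given in the Appendix.

## 2. The problem and the notation

Fix an integer $k\ge2$ and put $Q(x)=\sum_{j=1}^d|x_j|^k$. Let $N(d,n)$ be the number of $x\in\mathbb Z^d$ with $Q(x)=n$. Define
$$A_nf(x)=\frac1{N(d,n)}\sum_{Q(y)=n}f(x-y),\qquad A_*f=\sup_{n\ge0}|A_nf|,$$
with $A_n=0$ if the sphere is empty. We want to bound the norm $\mathcal C_p(d,k)$ of $A_*$ on $\ell^p(\mathbb Z^d)$. It is enough to consider finitely supported $f$.

We write $e(t)=e^{2\pi it}$, $\widehat f(\xi)=\sum_xf(x)e(x\cdot\xi)$ and $p'=p/(p-1)$. The distance from $t$ to $\mathbb Z$ is $\|t\|$. The function $\chi(x)=(-1)^{x_1+\dots+x_d}$ is identified with the operator of multiplication by it. We also set
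$$L(\xi)=\sum_{j=1}^d\sin^2\pi\xi_j,\qquad \omega(u)=\min(u,1/u).$$

Constants $c,C>0$, and those implied by $\asymp$ and $O(\cdot)$, never depend on $d$, $n$, $f$ or the parameter $\lambda$ introduced below, unless this is indicated. In Section 3 and Appendices A–C they depend only on their subscripts. Elsewhere they may depend on $k$, and on $p$ in statements involving $p$.

Besides standard interpolation theorems, we use three published results.

**[R1]** (Stein [23, Chapters III and IV].) For a symmetric diffusion semigroup $(P_u)_{u>0}$ and $1<p<\infty$, the functions $\sup_u|P_uf|$ and $(\int_0^\infty u|\partial_uP_uf|^2du)^{1/2}$ have $L^p$ norm at most $C_p\|f\|_p$, where $C_p$ depends only on $p$.

From now on $P_u$ is the heat semigroup on $\mathbb Z^d$, with multiplier $e^{-uL(\xi)}$. The result also applies to the semigroup with multiplier $e^{-uL(q\xi)}$, for any integer $q\ge1$.

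**[R2]** (Weyl's inequality, in the form of [8, Lemma 4.4].) Let $g$ be a real polynomial of degree at most $k$, in which $x^k$ has coefficient $t$. If $0<\delta<1/2$ and $|\sum_{x=1}^Ue(g(x))|\ge\delta U$, then there is an integer $1\le q\le C\delta^{-C}$ with $\|qt\|\le C\delta^{-C}U^{-k}$. Here $C$ depends only on $k$.

**[R3]** (Magyar, Stein and Wainger [15].) For $1<p<\infty$, one has $\mathcal C_p(d,2)<\infty$ if and only if $d\ge5$ and $p>d/(d-2)$.

## 3. Idealized setup: product measures

We first replace the sphere by a measure with independent coordinates. For $|z|<1$ let
$$\mathsf h(z)=\sum_{x\in\mathbb Z}z^{|x|^k},$$
which is the Jacobi $\theta$-function when $k=2$. To each $\lambda>0$ we attach the numbers
$$r=e^{-s}=\frac{\lambda}{1+\lambda},\qquad R=(1+\lambda)^{1/k},\qquad\theta=\min(1,\lambda),\qquad v=\theta R^2 .$$
They satisfy $R^{-k}\le s\le1/\lambda$. In particular, $s\le2R^{-k}$ when $\lambda\ge1$.

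Let $\mu_\lambda(x)=r^{|x|^k}/\mathsf h(r)$. This probability measure on $\mathbb Z$ has width of order $R$, mass of order $\theta$ away from the origin, and variance of order $v$. Let $G_\lambda$ be convolution with $\mu_\lambda^{\otimes d}$, and let $M_\lambda$ be its multiplier. The same formulas define $\mu_\zeta$, $G_\zeta$ and $M_\zeta$ for complex $\zeta$ in a sector around the positive axis; see Lemma 7.

Dimension-free bounds will come from the fact that a tensor product of contractions is a contraction. For $\eta:\mathbb Z\to\mathbb C$, put
$$\|\eta\|_{(v)}=\sum_{x\ne0}|\eta(x)|\,(1+x^2/v).$$

**Proposition 1.** *For $1<p\le2$ there is $c_p>0$ with the following property. If $\eta:\mathbb Z\to\mathbb C$ is even, $\sum_x\eta(x)=0$ and $\|\eta\|_{(v)}\le c_p$, then convolution with $\mu_\lambda+\eta$ is a contraction on $\ell^p(\mathbb Z)$. Hence convolution with $(\mu_\lambda+\eta)^{\otimes d}$ is a contraction on $\ell^p(\mathbb Z^d)$.*

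This is in the spirit of the analyticity of symmetric Markov semigroups [13]. With Cauchy's inequality, it bounds $\partial_\lambda G_\lambda$ on $\ell^p$. Affine perturbations of the one-dimensional factor were used to a similar end for cubes in [19], through multiplier estimates and fractional integration.

**Theorem 1.** *Let $1<p\le2$.*

*(i) One has $\|\sup_{\lambda>0}|G_\lambda f|\|_p\le C_p\|f\|_p$, where $C_p$ is independent of $d$ and $k$.*

*(ii) There is $\varepsilon_p>0$ such that $G_\triangle f=\sup_{|\arg\zeta|\le\varepsilon_p}|G_\zeta f|$ satisfies $\|G_\triangle f\|_p\le C_{k,p}\|f\|_p$.*

For $k=2$, part (i) is due to Mirek, Szarek and Wróbel [18]. Our proof combines Proposition 1 with the bootstrap of Nagel, Stein and Wainger [20], as developed in [4, 7]. The passage to a sector follows the interpolation argument used for semigroups in [6, 23].

## 4. Counting lattice points on a sphere

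Put
$$\kappa_{\lambda,t}(x)=\mu_\lambda(x)e(t|x|^k),\qquad\varphi(t)=\sum_x\kappa_{\lambda,t}(x)=\frac{\mathsf h(re(t))}{\mathsf h(r)},\qquad\Phi(t)=\varphi(t)^de(-nt).$$
The number $N(d,n)$ is the coefficient of $z^n$ in $\mathsf h(z)^d$. Therefore
$$\Pi_n:=\frac{N(d,n)\,r^n}{\mathsf h(r)^d}=\int_{-1/2}^{1/2}\Phi(t)\,dt. \tag{1}$$

To treat operators we need bounds for $\varphi$ that survive the insertion of a linear phase. Define
$$w(\lambda,t)=\sup_\xi|\widehat\kappa_{\lambda,t}(\xi)|,\qquad H(\lambda,t)=\min_{q\ge1}\big(q+R^k\|qt\|\big).$$
Note that $|\varphi(t)|\le w(\lambda,t)\le1$.

**Lemma 2.** *There is $\gamma=\gamma(k)>0$ such that, for all $\lambda>0$:*

*(i) $w(\lambda,t)\le CH(\lambda,t)^{-\gamma}$ and $\int_0^1w(\lambda,t)^{3/\gamma}dt\le CR^{-k}$;*

*(ii) the quantity $\exp(-c\theta\min(1,R^{2k}t^2))$ bounds $|\varphi(t)|$ for $|t|\le1/2$, and bounds $w(\lambda,t)$ for $|t|\le1/4$.*

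Let $\mathsf a(\lambda)$ and $\mathsf b(\lambda)$ be the mean and the variance of $|x|^k$ under $\mu_\lambda$. The saddle-point equation for (1) is $d\,\mathsf a(\lambda)=n$.

**Proposition 3.** *For $n\ge1$ this equation has a unique solution $\lambda_n$, and $\lambda_n\asymp n/d$. There are $n_0$ and $\varepsilon_0\in(0,1/4)$, depending only on $k$, for which the following holds. Let $\min(n,d)\ge n_0$ and $|\lambda-\lambda_n|\le\lambda_n/d$. Put $\sigma^2=d\,\mathsf b(\lambda)$, $\nu=d\theta$ and $u=R^kt$. Then $\nu\asymp\min(n,d)$, $\sigma\asymp\sqrt\nu R^k$, and*
$$\Phi(t)=e^{-2\pi^2\sigma^2t^2}+O\big((|u|+\nu|u|^3)e^{-c\nu u^2}\big)\qquad(|u|\le\varepsilon_0), \tag{2}$$
$$\int_{\varepsilon R^{-k}<|t|\le1/2}|\Phi(t)|\,dt\le CR^{-k}e^{-c\varepsilon^2\nu}\qquad(0<\varepsilon\le\varepsilon_0), \tag{3}$$
$$\Pi_n=\frac{1+O(\nu^{-1/2})}{\sqrt{2\pi}\,\sigma}\ge\frac1{4\sigma}. \tag{4}$$

The count in [5] concerns balls with $k=2$ and $n/d$ fixed. For our purpose it is essential that (4) holds with no restriction on $n/d$.

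## 5. From product measures to spheres

Let $K_{\lambda,t}$ be convolution with $\kappa_{\lambda,t}^{\otimes d}$. Comparing kernels gives the operator form of (1), valid for every $\lambda>0$:
$$A_n=\frac1{\Pi_n}\int_{-1/2}^{1/2}e(-nt)K_{\lambda,t}\,dt. \tag{5}$$
Since $(-1)^{Q(x)}=\chi(x)$, we have $K_{\lambda,t+1/2}=\chi K_{\lambda,t}\chi$. The point $t=1/2$ therefore contributes as much as the saddle point $t=0$. This leads to the approximation
$$\widetilde A_n=G_{\lambda_n}+(-1)^n\chi G_{\lambda_n}\chi,$$
which for $k=2$ is the analogue of the two-term models in [9, 11].

The main difficulty is the rest of the circle. The contribution of a fixed rational such as $t=1/3$ is small when $d$ is large, but it does not decay as $n\to\infty$. It cannot be summed over $n$, or even over dyadic blocks of $n$. The next result handles all scales together. Let
$$\mathcal G=\{(1+1/d)^i:i\in\mathbb Z\},\qquad O_\lambda=\{t:\varepsilon R^{-k}<|t|\le1/4\}.$$

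**Proposition 4.** *There is $D_k$ such that, for $1<p\le2$, $d\ge D_kp'$ and $0<\varepsilon<1/4$,*
$$\Big\|\sup_{\lambda\in\mathcal G,\ \lambda\ge1}R^k\int_{O_\lambda}|K_{\lambda,t}f|\,dt\Big\|_p\le Ce^{-cd}\|f\|_p,$$
*where $c$ and $C$ depend only on $k$, $p$ and $\varepsilon$.*

Together with Theorem 1(ii) and Proposition 3, this gives the approximation theorem.

**Theorem 2.** *There is $D_k$ such that, for $1<p\le2$, $d\ge D_kp'$ and $n_*\ge1$,*
$$\Big\|\sup_{n\ge n_*}|A_nf-\widetilde A_nf|\Big\|_p\le\frac{C_{k,p}}{\min(n_*,d)}\,\|f\|_p .$$

Our main result follows quickly.

**Theorem 3.** *For every $p>1$ there is $C_p$, depending only on $p$, with the following property. For every integer $k\ge2$ there is $d_0(k,p)$ such that*
$$\|A_*f\|_{\ell^p(\mathbb Z^d)}\le C_p\|f\|_{\ell^p(\mathbb Z^d)}\qquad\text{for all }d\ge d_0(k,p).$$

*Proof.* By interpolation with $\ell^\infty$, we may assume $p\le2$. Theorem 1(i) bounds the norm of $\sup_{n\ge1}|\widetilde A_nf|$ by $C_p'\|f\|_p$, with $C_p'$ independent of $k$. Theorem 2 with $n_*=1$ then shows that $B_p=\sup_{d\ge D_2p'}\mathcal C_p(d,2)$ is finite.

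For general $k$, fix an integer $n_*$ larger than the constant $C_{k,p}$ of Theorem 2. For $d\ge\max(n_*,D_kp')$, the supremum over $n\ge n_*$ has norm at most $C_p'+1$.

Now let $n<n_*$. The sphere contains the $2^n\binom dn$ vectors that have $n$ entries equal to $\pm1$ and all other entries zero. Each of its other points has at most $n-1$ nonzero entries, so there are $O_n(d^{n-1})$ of them. The kernels of $A_n$ for degree $k$ and for degree $2$ thus differ by $O_n(1/d)$ in $\ell^1$. For large $d$, the supremum over $n<n_*$ has norm at most $B_p+1$. We may take $C_p=C_p'+B_p+2$. ∎

Only finitely many dimensions lie below $d_0(k,p)$, so [R3] gives the following consequence.

**Corollary 5.** *For $p>1$ and $k\ge2$, the finite terms of the sequence $(\mathcal C_p(d,k))_{d\ge1}$ are bounded. In particular,*
$$\sup\{\mathcal C_p(d,2):d\ge5,\ p>d/(d-2)\}<\infty .$$

## 6. Tightness of the assumptions

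The range in Corollary 5 is optimal by [R3]. We now examine the other assumptions. Parts (i) and (ii) below use standard test functions.

**Proposition 6.** *Let $1<p<\infty$.*

*(i) For $k=1$, one has $\mathcal C_p(d,1)=\infty$ in every dimension.*

*(ii) If $k\ge2$ and $n_0\le d\le kp'$, then $\mathcal C_p(d,k)=\infty$.*

*(iii) For $k\ge2$ and all large $n$, one has $\liminf_{d\to\infty}\|A_n-\widetilde A_n\|_{p\to p}\ge c/n$.*

Thus the dimension in Theorem 2 must grow linearly in $p'$ as $p\to1$, and the factor $1/n_*$ has the right order.

*Proof.* (i) Let $f$ be the indicator of $\{\sum x_j=0,\ \max|x_j|\le U\}$, a set of at most $(2U+1)^{d-1}$ points. Suppose that $0\le x_j\le U/d$ for all $j$, and take $n=\sum x_j$. Then $f(x-y)=1$ for every point $y$ of the sphere with nonnegative entries. Hence $A_nf(x)\ge2^{-d}$ at $(U/d)^d$ or more points. Let $U\to\infty$.

(ii) For the indicator $f$ of the origin, $\|A_*f\|_p^p=\sum_nN(d,n)^{1-p}$, the sum being over nonempty spheres. By (4), all large $n$ occur. Hölder's inequality and the bound $\sum_{n\le2U}N(d,n)\le C_dU^{d/k}$ give
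$$\sum_{U<n\le2U}N(d,n)^{1-p}\ge c_dU^{p-(p-1)d/k}\ge c_d .$$
So the series diverges.

(iii) The norm of a convolution operator on $\ell^p$ is at least the supremum of its multiplier. Take $\xi=(\alpha,\dots,\alpha)$ with $\cos2\pi\alpha=1-1/n$, and let $d\to\infty$. By the count in the proof of Theorem 3, the multiplier of $A_n$ tends to $(1-1/n)^n$. Since $2d\lambda_n\to n$, that of $\widetilde A_n$ tends to $e^{-1}+(-1)^ne^{1-2n}$. The difference is of order $1/n$. ∎

## 7. Concluding remarks

An average over a ball $\{Q\le n\}$ is a convex combination of spherical averages, and the maximal function over balls is bounded in each fixed dimension. Hence Theorem 3 contains the ball theorem of [9, 11] and extends it to integer degrees $k\ge3$.

The arithmetic input [R2] is weak, but its strength affects only $D_k$ and the constant in Theorem 2. For $k\ge3$ we do not decide in which of the dimensions below $d_0(k,p)$ the operator is bounded. Nor have we tried to find the growth of $C_p$ as $p\to1$.

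## Appendix A. One-dimensional estimates

Put $\psi(\xi)=\min(1,v\|\xi\|^2)$. For $x\in\mathbb Z$,
$$1-\cos2\pi x\xi\le C\min(1,x^2\|\xi\|^2)\le C(1+x^2/v)\,\psi(\xi). \tag{6}$$

**Lemma 7.** *The following hold with absolute constants.*

*(i) $\mathsf h(r)\asymp R$ and $\|\mu_\lambda\|_{(v)}\le C$. Moreover,*
$$\mu_\lambda(x)\ge c\theta/R\quad(1\le|x|\le R),\qquad\mu_\lambda(x)\le C\theta R^{-1}e^{-(|x|/R)^k}\quad(x\ne0).$$

*(ii) $1-\widehat\mu_\lambda\le C\psi$ and $1-\widehat\mu_\lambda^{\,2}\ge c\psi$.*

*(iii) There is $\delta_0>0$ such that, if $|\zeta-\lambda|\le\delta_0\lambda$, then $\mu_\zeta$ is well defined, $|M_\zeta|\le1$, and*
$$|M_\zeta-e^{-uL}|^2\le C\omega(uL)\qquad\text{for }v/4\le u\le4v. \tag{7}$$

*Proof.* (i) Since $s\ge R^{-k}$ and $y^k\ge y-1$ for $y\ge0$, we have
$$r^{|x|^k}\le e^{-(|x|/R)^k}\le e^{1-|x|/R}.$$
Hence $\mathsf h(r)\le CR$. If $\lambda\ge1$, then $r^{|x|^k}\ge e^{-2}$ for $|x|\le R$. If $\lambda\le1$, then $R\le\sqrt2$ and $\lambda/2\le r\le\lambda$, and for $x\ne0$,
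$$r^{|x|^k}\le\lambda e^{-s(|x|^k-1)}\le\lambda e^{1-(|x|/R)^k}.$$
All the claims follow.

(ii) The first bound follows from (6) and (i). By (i), $\mu_\lambda*\mu_\lambda(y)\ge c\theta/R$ for $1\le y\le R$. With $U=\lfloor R\rfloor$, we obtain
$$1-\widehat\mu_\lambda(\xi)^2\ge\frac{c\theta}R\sum_{y=1}^U(1-\cos2\pi y\xi)\ge c\theta\min(1,R^2\|\xi\|^2)=c\psi(\xi).$$
For the second inequality, use $1-\cos2\pi y\xi\ge8y^2\|\xi\|^2$ if $U\|\xi\|\le1/2$. Otherwise the sum is at least $U+\frac12-\frac1{4\|\xi\|}\ge U/2$.

(iii) Let $|\zeta-\lambda|\le\delta\lambda$ with $\delta\le1/16$, and put $s_\zeta=\log(1+1/\zeta)$. Since $\partial_\zeta s_\zeta=-1/(\zeta(1+\zeta))$, we have $|s_\zeta-s|\le2\delta R^{-k}\le s/8$. By (i), for $x\ne0$,
$$\frac{|e^{-s_\zeta|x|^k}-e^{-s|x|^k}|}{\mathsf h(r)}\le C\delta\theta R^{-1}e^{-(|x|/R)^k/2}.$$
For small $\delta$, it follows that $\mathsf h(e^{-s_\zeta})/\mathsf h(r)=1+O(\delta)$ and $\|\mu_\zeta-\mu_\lambda\|_{(v)}\le C\delta$. The difference $\mu_\zeta-\mu_\lambda$ is even and has sum zero, so (6) gives $|\widehat\mu_\zeta-\widehat\mu_\lambda|\le C\delta\psi$. For a small enough $\delta_0$, part (ii) yields
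$$|\widehat\mu_\zeta|\le1-c\psi,\qquad|1-\widehat\mu_\zeta|\le C\psi .$$

The total variation of $x\mapsto e^{-s_\zeta|x|^k}$ is at most $2|s_\zeta|/\operatorname{Re}s_\zeta\le3$. Summation by parts gives $|\widehat\mu_\zeta(\xi)|\le C/(R\|\xi\|)$. Since $v\le R^2$, these bounds imply $|\widehat\mu_\zeta(\xi)|^2\le(1+cv\|\xi\|^2)^{-1}$. Taking products over the coordinates, we get $|M_\zeta|^2\le(1+cvL)^{-1}$ and $|1-M_\zeta|\le CvL$. This proves (7). ∎

## Appendix B. Proof of Proposition 1

For $a,b\in\mathbb C$, let $A$ and $B$ have the same arguments as $a$ and $b$, with $|A|=|a|^{p/2}$ and $|B|=|b|^{p'/2}$. We need two scalar inequalities.

The first is
$$\frac{|a|^p}p+\frac{|b|^{p'}}{p'}-\operatorname{Re}a\bar b\ge c_p|A-B|^2. \tag{8}$$
Put $X=|A|$ and $Y=|B|$, and let $\alpha$ be the angle between $a$ and $b$. The weighted arithmetic–geometric mean inequality gives
$$\frac{X^2}p+\frac{Y^2}{p'}-\frac{(X-Y)^2}{p'}=\Big(\frac1p-\frac1{p'}\Big)X^2+\frac2{p'}XY\ge X^{2/p}Y^{2/p'},$$
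a refinement of Young's inequality found in [12]. So the left side of (8) is at least
$$(X-Y)^2/p'+X^{2/p}Y^{2/p'}(1-\cos\alpha),$$
whereas $|A-B|^2=(X-Y)^2+2XY(1-\cos\alpha)$. If $X$ and $Y$ are within a factor $2$ of each other, then $X^{2/p}Y^{2/p'}\ge XY/2$. Otherwise $XY\le2(X-Y)^2$. In both cases (8) follows.

The second is
$$|a_1-a_2|\,|b_1-b_2|\le C_p\,\operatorname{diam}\{A_1,A_2,B_1,B_2\}^2. \tag{9}$$
Let $\rho$ be the largest modulus of the four points and $\delta$ their diameter. If $\delta\ge\rho/2$, the left side is at most $4\rho^2\le16\delta^2$. Otherwise their convex hull lies in the annulus $\rho/2\le|z|\le\rho$. On this hull, the maps $A\mapsto a$ and $B\mapsto b$ are Lipschitz with constants $C_p\rho^{2/p-1}$ and $C_p\rho^{2/p'-1}$. The exponents add up to zero, which proves (9).

Now let $f,g$ be finitely supported on $\mathbb Z$. Obtain $F$ from $f$ by the map $a\mapsto A$, and $\Gamma$ from $g$ by the map $b\mapsto B$. Write $\mu=\mu_\lambda$ and
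$$\mathcal D=\sum_{x,y}\mu(y)|F(x-y)-\Gamma(x)|^2=\int_0^1(1-\widehat\mu^{\,2})|\widehat F|^2+\|\mu*F-\Gamma\|_2^2 .$$
By (8),
$$\operatorname{Re}\langle\mu*f,g\rangle\le\|f\|_p^p/p+\|g\|_{p'}^{p'}/p'-c_p\mathcal D. \tag{10}$$

Lemma 7(ii) gives $\int\psi|\widehat F|^2\le C\mathcal D$, and then $\|F-\mu*F\|_2^2\le C\mathcal D$. Using (6) as well, we obtain
$$\|F-\Gamma\|_2^2\le C\mathcal D,\qquad\|F(\cdot-y)-F\|_2^2\le C(1+y^2/v)\mathcal D .$$
Since $\eta$ is even and has sum zero,
$$\langle\eta*f,g\rangle=-\frac12\sum_{y\ne0}\eta(y)\sum_x\big(f(x-y)-f(x)\big)\overline{\big(g(x-y)-g(x)\big)} .$$
By (9), the modulus of the inner sum is at most $C_p(\|F(\cdot-y)-F\|_2^2+\|F-\Gamma\|_2^2)$. Hence $|\langle\eta*f,g\rangle|\le C_p\|\eta\|_{(v)}\mathcal D$.

When $\|\eta\|_{(v)}$ is small, this is absorbed by the last term of (10). Thus $\operatorname{Re}\langle(\mu+\eta)*f,g\rangle\le1$ whenever $\|f\|_p=\|g\|_{p'}=1$, which is the first claim. For the second, apply the first in each coordinate in turn. ∎

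## Appendix C. Proof of Theorem 1

**Step 1: a single scale.** The map $\lambda\mapsto v$ is an increasing homeomorphism of $(0,\infty)$. For $j\in\mathbb Z$ let $I_j=\{\lambda:2^j\le v\le2^{j+1}\}$, and put
$$T_jg=\sup_{\lambda\in I_j}|G_\lambda g-P_{2^j}g| .$$

Since $\mathsf h(r)^2\asymp R^2\asymp\max(1,v)$, the function $\mathsf h(r)$ varies by a bounded factor on $I_j$. Both $r^{|x|^k}$ and $\mathsf h(r)$ are nondecreasing in $\lambda$. Hence $\int_{I_j}|\partial_\lambda\mu_\lambda(x)|d\lambda\le C\mu_{\max I_j}(x)$, and Lemma 7(i) gives
$$\int_{I_j}\|\partial_\lambda\mu_\lambda\|_{(2^j)}\,d\lambda\le C .$$

The kernel of $\partial_\lambda G_\lambda$ is the derivative at $z=0$ of $(\mu_\lambda+z\,\partial_\lambda\mu_\lambda)^{\otimes d}$. Proposition 1 and Cauchy's inequality therefore give $\|\partial_\lambda G_\lambda\|_{p\to p}\le C_p\|\partial_\lambda\mu_\lambda\|_{(2^j)}$ on $I_j$. Parametrize $I_j$ by $\tau\in[0,1]$, proportionally to arc length for the norm $\|\cdot\|_{(2^j)}$. Then
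$$\|G_{\lambda(\tau)}-G_{\lambda(\tau')}\|_{p\to p}\le C_p|\tau-\tau'|\qquad(1<p\le2). \tag{11}$$

We use the usual dyadic chaining bound. If $g_\tau(x)$ is continuous in $\tau$ and $\|g_\tau-g_{\tau'}\|_p\le B|\tau-\tau'|^\beta$ with $\beta>1/p$, then
$$\Big\|\sup_\tau|g_\tau-g_0|\Big\|_p\le B\sum_{i\ge0}2^{i/p-i\beta}.$$
With $\beta=1$, this gives
$$\|T_jg\|_p\le C_p\|g\|_p\qquad(1<p\le2). \tag{12}$$
By (7), and by (11) for $p=2$, we also have $|M_{\lambda(\tau)}-M_{\lambda(\tau')}|\le C|\tau-\tau'|^{3/4}\omega(2^jL)^{1/8}$. Chaining with $\beta=3/4$, and using (7) at $\tau=0$, we get
$$\|T_jg\|_2^2\le C\int\omega(2^jL)^{1/4}|\widehat g|^2 . \tag{13}$$
Summing over $j$ and using [R1] proves (i) for $p=2$.

**Step 2: the bootstrap.** Let $\Delta_j=P_{2^j}-P_{2^{j+1}}$. By the Cauchy–Schwarz inequality and [R1],
$$\Big\|\Big(\sum_j|\Delta_jf|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p\qquad(1<p<\infty). \tag{14}$$
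Put $W_lf=\sup_jT_j\Delta_{j+l}f$. Since $f=\sum_j\Delta_jf$ in $\ell^2$, we have $\sup_jT_jf\le\sum_{l\in\mathbb Z}W_lf$. The multiplier of $\Delta_j$ is at most $C\omega(2^jL)$, and $\omega(u)\omega(2^lu)\le2^{-|l|}$. So (13) gives
$$\|W_lf\|_2\le C2^{-|l|/8}\|f\|_2 . \tag{15}$$

Suppose that (i) holds for some $p_1\in(1,2]$, and let $p_0\in(1,2)$. By positivity of $G_\lambda$ and $P_u$, the map $(g_j)\mapsto(T_jg_j)$ is bounded on $\ell^{p_1}(\mathbb Z^d;\ell^\infty)$. By (12), it is bounded on $\ell^{p_0}(\mathbb Z^d;\ell^{p_0})$. Linearizing the suprema and interpolating, we find that it is bounded on $\ell^{p_2}(\mathbb Z^d;\ell^2)$, where
$$\frac1{p_2}=\frac12+\frac{1-p_0/2}{p_1}.$$

By (14), the $W_l$ are then uniformly bounded on $\ell^{p_2}$. Interpolation with (15) makes their norms on $\ell^p$ summable in $l$, for $p_2<p\le2$. Since $p_0$ may be arbitrarily close to $1$, claim (i) holds for all $p\le2$ with $p'<2p_1'$. Starting from $p_1=2$, any $p>1$ is reached in finitely many steps. None of the constants depends on $k$.

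**Step 3: the sector.** Put $v_i=v(2^i)$, so that $(3/2)^{2/k}\le v_{i+1}/v_i\le4$. Let
$$\Omega_i=\{\zeta:2^i\le|\zeta|\le2^{i+1},\ |\arg\zeta|\le\delta_0/4\},$$
and let $\Omega_i'$ be its neighborhood of radius $2^i\delta_0/4$. Estimate (7) holds on $\Omega_i'$ with $u=v_i$. The sub-mean value inequality for holomorphic functions gives
$$\sup_{\zeta\in\Omega_i}|G_\zeta f(x)-P_{v_i}f(x)|^2\le C4^{-i}\int_{\Omega_i'}|G_\zeta f(x)-P_{v_i}f(x)|^2\,d\mathrm{Area}(\zeta).$$
Sum over $x$ and $i$, and use Plancherel's theorem and $\sum_i\omega(v_iL)\le C_k$. With [R1], this proves (ii) for $p=2$, with $\varepsilon_2=\delta_0/4$.

For $p<2$, choose $p_0\in(1,p)$ and write $1/p=(1-\vartheta)/p_0+\vartheta/2$. Given functions $\lambda(x)>0$ and $\alpha(x)\in[-\varepsilon_2,\varepsilon_2]$, consider the operators
$$f\longmapsto\big(G_{\lambda(x)\exp(iz\alpha(x))}f(x)\big)_{x\in\mathbb Z^d},\qquad0\le\operatorname{Re}z\le1 .$$
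Their matrix entries are holomorphic in $z$, and bounded because $|M_\zeta|\le1$. They are uniformly bounded on $\ell^{p_0}$ when $\operatorname{Re}z=0$, by (i), and on $\ell^2$ when $\operatorname{Re}z=1$. Stein's interpolation theorem at $z=\vartheta$ proves (ii), with $\varepsilon_p=\vartheta\varepsilon_2$. ∎

## Appendix D. Proofs of Lemma 2 and Proposition 3

Let $X,X'$ be independent with law $\mu=\mu_\lambda$, and put $Y=|X|^k-|X'|^k$.

**Proof of Lemma 2(i).** Put $\delta=w(\lambda,t)$. If $\delta\le2\mu(0)$, then $\delta\le C/R$, so $H\le2R^k\le C\delta^{-k}$.

Otherwise, there is $\xi$ with $|\sum_{x\ge1}\mu(x)e(tx^k+\xi x)|\ge\delta/4$. This sum equals $\sum_{U\ge1}\beta_US_U$, where
$$\beta_U=\mu(U)-\mu(U+1)\ge0,\qquad S_U=\sum_{x=1}^Ue(tx^k+\xi x).$$
We have $\sum\beta_U\le C/R$ and $\sum U\beta_U\le1/2$. For small $c_1$, the terms with $U\le c_1\delta R$ contribute at most $\delta/8$. Hence $|S_U|\ge\delta U/4$ for some $U>c_1\delta R$, and [R2] gives $H\le C\delta^{-C}$. This proves the first claim.

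The set $\{t\in[0,1]:H\le y\}$ has measure at most $2y^2R^{-k}$, and $H\ge1$. Thus $\int_0^1H^{-3}dt\le CR^{-k}$, which gives the second claim.

**Proof of Lemma 2(ii).** Let $\Xi(t)=\mathbf E\|tY\|^2$. Then
$$8\,\Xi(t)\le1-|\varphi(t)|^2\le2\pi^2\,\Xi(t).$$
Using the symmetry $(X,X')\mapsto(-X,-X')$, we also have
$$1-|\widehat\kappa_{\lambda,t}(\xi)|^2\ge4\,\mathbf E\big(\|tY+\xi(X-X')\|^2+\|tY-\xi(X-X')\|^2\big)\ge2\,\Xi(2t).$$
It therefore suffices to show that
$$\Xi(t)\ge c\theta\min(1,R^{2k}t^2)\qquad(|t|\le1/2). \tag{16}$$

By (i), there is $H_0\ge2$ such that $|\varphi(t)|\le1/2$ whenever $H\ge H_0$. In that case (16) holds. Put $c_2=(4H_0^2)^{-1/k}$. If $R\le8H_0/c_2$, then (16) follows from $\Xi(t)\ge\mu(0)\mu(1)t^2$.

In the remaining case, $\lambda\ge1$ and $t=a/q+\beta$, with $(a,q)=1$, $q\le H_0$ and $|\beta|\le H_0R^{-k}$. When $0\le X,X'\le c_2R$, we have $|\beta Y|\le1/(4H_0)$. There are two possibilities.

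- If $q\ge2$, require in addition $X\equiv1$ and $X'\equiv0\pmod q$. Then $\|tY\|\ge1/(2H_0)$.
- If $q=1$, we may take $\beta=t$. Require in addition $X\ge c_2R/2$ and $X'\le c_2R/4$. Then $\|tY\|\ge cR^k|t|$.

By Lemma 7(i), each of these events has probability at least $c$. This proves (16). ∎

**Proof of Proposition 3.** Lemma 7(i) gives $\mathbf E|X|^{ik}\le C\theta R^{ik}$ for $i=1,2,3$. The event $\{R/2\le X\le R,\ 0\le X'\le R/4\}$ has probability at least $c\theta$. Hence
$$\mathsf b=\tfrac12\mathbf EY^2\asymp\theta R^{2k}\asymp\lambda(1+\lambda).$$
Since $\mathsf a'(\lambda)=\mathsf b(\lambda)/(\lambda(1+\lambda))\asymp1$ and $\mathsf a(0+)=0$, the saddle point exists, is unique, and satisfies $\lambda_n\asymp n/d$. The estimates for $\nu$ and $\sigma$ follow. So does the bound $|d\,\mathsf a(\lambda)-n|\le C\lambda_n\le CR^k$.

For small $|u|$, Taylor's formula gives
$$\log\varphi(t)=2\pi i\,\mathsf at-2\pi^2\mathsf bt^2+O(\theta|u|^3).$$
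Consequently,
$$\Phi(t)=\exp\big(-2\pi^2\sigma^2t^2+iO(|u|)+O(\nu|u|^3)\big),$$
where the term $O(|u|)$ is real and $\sigma^2t^2\asymp\nu u^2$. For small $\varepsilon_0$, the cubic term is at most half of the quadratic one. This proves (2).

Let $d\ge6/\gamma$. On the domain of integration in (3), Lemma 2(ii) gives $|\Phi|\le e^{-c\varepsilon^2\nu}w^{3/\gamma}$. So (3) follows from Lemma 2(i).

Finally, the error term in (2) has integral $O(R^{-k}/\nu)$ with respect to $t$. The integral (3) and the Gaussian tail are exponentially small in $\nu$, relative to $R^{-k}$. Thus (1) gives (4), provided that $n_0$ is large enough. ∎

## Appendix E. Proof of Proposition 4

Taking a supremum inside the integral over the circle is a device from [14, 15], where it is applied to one dyadic block of radii at a time. We apply it to all radii at once.

**Step 1: labeling the circle.** Fix integers $q\ge1$ and $|a|\le q$, and a real number $\beta$. Put
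$$\Lambda=q(1+|\beta|),\qquad t_\lambda=a/q+\beta s .$$
Call $\lambda\in\mathcal G\cap[1,\infty)$ *admissible* if $t_\lambda\in O_\lambda$ and $H(\lambda,t_\lambda)\ge\Lambda$. Let $\mathcal T_{a,q,\beta}f$ be the supremum of $|K_{\lambda,t_\lambda}f|$ over admissible $\lambda$, or zero if there is none.

Given $\lambda\in\mathcal G\cap[1,\infty)$ and $t\in O_\lambda$, choose $q$ attaining $H(\lambda,t)$, let $a$ be an integer nearest to $qt$, and put $\beta=(t-a/q)/s$. Since $sR^k\ge1$, the parameter $\lambda$ is admissible for this triple. Since $sR^k\le2$, it follows that
$$\sup_{\lambda\in\mathcal G,\ \lambda\ge1}R^k\int_{O_\lambda}|K_{\lambda,t}f|\,dt\le2\sum_{q\ge1}\sum_{|a|\le q}\int_{\mathbb R}\mathcal T_{a,q,\beta}f\,d\beta. \tag{17}$$
By Lemma 2, every admissible $\lambda$ satisfies
$$w(\lambda,t_\lambda)\le\rho:=\min(e^{-c},C\Lambda^{-\gamma}).$$

**Step 2: one-dimensional bounds.** Write $\kappa_\lambda=\kappa_{\lambda,t_\lambda}$ and $\varrho=s^{-1/k}\asymp R$. Then
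$$\kappa_\lambda(x)=\frac{e(a|x|^k/q)\,\Psi(|x|/\varrho)}{\mathsf h(r)},\qquad\Psi(y)=e^{-(1-2\pi i\beta)y^k}.$$
The function $\Psi$ does not depend on $\lambda$. On $[0,\infty)$ it has $L^1$ norm at most $1$ and total variation at most $C(1+|\beta|)$.

Split $\mathbb Z\setminus\{0\}$ into the $2q$ progressions $\{\pm(j+qy):y\ge0\}$, $1\le j\le q$. The factor $e(a|x|^k/q)$ is constant on each of them. Summation by parts gives
$$|\widehat\kappa_\lambda(\xi)|\le\frac{C\Lambda}{R\|q\xi\|}. \tag{18}$$

For an integer $b$, the factor $e(bx/q)$ is also constant on each progression. Comparing a Riemann sum with its integral, we have
$$\sum_{y\ge0}\Psi\Big(\frac{j+qy}\varrho\Big)=\frac\varrho q\int_0^\infty\Psi+O(1+|\beta|).$$
Similarly, $\mathsf h(r)=2\varrho\int_0^\infty e^{-y^k}dy+O(1)$. Therefore
$$\widehat\kappa_\lambda(b/q)=J_b+O(\Lambda/R), \tag{19}$$
where $J_b$ does not depend on $\lambda$. If $b$ is an integer nearest to $q\xi$, the bound $\sum|x|\mu_\lambda(x)\le CR$ gives
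$$|\widehat\kappa_\lambda(\xi)-\widehat\kappa_\lambda(b/q)|\le CR\|q\xi\|. \tag{20}$$

**Step 3: the $\ell^2$ bound.** We claim that
$$\|\mathcal T_{a,q,\beta}f\|_2\le Cd^{3/2}\Lambda\rho^{d-1}\|f\|_2. \tag{21}$$
By monotone convergence, we may restrict the supremum to a finite set of admissible $\lambda$. Let $\lambda^*$ be its largest element. For $\xi\in\mathbb R^d/\mathbb Z^d$, let $b_j$ be the integer nearest to $q\xi_j$, which is unique for almost every $\xi$. Put
$$\tau=\max_j\|q\xi_j\|,\qquad\mathfrak m_\lambda(\xi)=\prod_j\widehat\kappa_\lambda(\xi_j),\qquad\mathfrak m(\xi)=\prod_j\widehat\kappa_{\lambda^*}(b_j/q).$$

Every factor in these products has modulus at most $\rho$. Apply (18) in a coordinate attaining $\tau$. Then apply (19) and (20) to the telescoped difference of the products, recalling that $\lambda\le\lambda^*$. We get
$$|\mathfrak m|\le\rho^d,\qquad|\mathfrak m_\lambda|\le\frac{C\Lambda\rho^{d-1}}{R\tau},\qquad|\mathfrak m_\lambda-\mathfrak m|\le Cd\rho^{d-1}\Big(R\tau+\frac\Lambda R\Big).$$
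Since $4\tau^2\le L(q\xi)\le\pi^2d\tau^2$, considering the cases $R\tau\le1$ and $R\tau>1$ gives
$$\big|\mathfrak m_\lambda(\xi)-\mathfrak m(\xi)e^{-R^2L(q\xi)}\big|\le Cd\Lambda\rho^{d-1}\big(\omega(R\tau)+1/R\big).$$

Each dyadic range of values of $R$ contains at most $Cd$ points of $\mathcal G\cap[1,\infty)$. So the sum over $\lambda$ of the squares of the left side is at most $Cd^3\Lambda^2\rho^{2d-2}$, uniformly in $\xi$. By Plancherel's theorem, the maximal function of these differences obeys (21). By [R1], the maximal function for the multipliers $\mathfrak m(\xi)e^{-R^2L(q\xi)}$ has norm at most $C\rho^d$. This proves (21).

**Step 4: interpolation.** Pointwise, $\mathcal T_{a,q,\beta}f\le\sup_\lambda G_\lambda|f|$. Apply Theorem 1(i) with the exponent $p_0$ defined by $p_0'=2p'$, and interpolate with (21). With $\vartheta=1/(p'-1)$, we obtain
$$\|\mathcal T_{a,q,\beta}f\|_p\le Cd^{3/2}\Lambda\rho^{\vartheta(d-1)}\|f\|_p .$$
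Choose $D_k$ so that $d\ge D_kp'$ implies $\vartheta(d-1)\ge10/\gamma$. Then
$$\rho^{\vartheta(d-1)}\le\rho^{\vartheta(d-1)/2}\rho^{5/\gamma}\le Ce^{-cd}\Lambda^{-5}.$$
Since $\sum_q(2q+1)\int_{\mathbb R}\Lambda^{-4}d\beta$ is finite, the proposition follows from (17). ∎

## Appendix F. Proof of Theorem 2

Enlarge $D_k$ so that $d\ge n_0$. Since $\|A_n-\widetilde A_n\|_{p\to p}\le3$ for every $n$, we may assume $n_*\ge n_0$.

For each $n\ge n_*$, let $\lambda=\lambda(n)$ be the largest point of $\mathcal G$ not exceeding $\lambda_n$. Proposition 3 applies to this $\lambda$. By (5) and the identity that follows it,
$$A_n=B_n+(-1)^n\chi B_n\chi,\qquad B_n=\frac1{\Pi_n}\int_{-1/4}^{1/4}e(-nt)K_{\lambda,t}\,dt .$$
As $\chi$ is an isometry, it suffices to estimate $B_n-G_{\lambda_n}$. Write $B_n=B_n^{\rm in}+B_n^{\rm out}$, according as $|t|\le\varepsilon R^{-k}$ or $t\in O_\lambda$. The number $\varepsilon\le\varepsilon_0$ is chosen next and depends only on $k$ and $p$.

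**The central arc.** Put $u=R^kt$ and $\zeta(t)=re(t)/(1-re(t))$. For complex $t$ with $|u|\le2\varepsilon$ and $\varepsilon$ small,
$$|\zeta(t)-\lambda|\le\frac{8\pi|t|\,r}{(1-r)^2}=8\pi|u|\lambda .$$
We fix $\varepsilon$ so small that these points lie in the sector of Theorem 1(ii). For real $t$ in this range, $K_{\lambda,t}=\varphi(t)^dG_{\zeta(t)}$. Hence
$$B_n^{\rm in}f(x)=\frac1{\Pi_n}\int_{|u|\le\varepsilon}\Phi(t)\,G_{\zeta(t)}f(x)\,dt .$$

For each $x$, the function $G_{\zeta(t)}f(x)$ is holomorphic in $u$ and bounded by $G_\triangle f(x)$ on $|u|\le2\varepsilon$. Cauchy's inequalities give, for $|u|\le\varepsilon$,
$$G_{\zeta(t)}f(x)=G_\lambda f(x)+u\,g_n(x)+O\big(u^2G_\triangle f(x)\big),\qquad|g_n(x)|\le CG_\triangle f(x).$$
They also give $|\lambda\,\partial_\lambda G_\lambda f|\le CG_\triangle f$, and hence $|G_\lambda f-G_{\lambda_n}f|\le Cd^{-1}G_\triangle f$.

By (1)–(4), with all integrals taken over $|u|\le\varepsilon$,
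$$\frac1{\Pi_n}\int\Phi\,dt=1+O(\sqrt\nu\,e^{-c\nu}),\qquad\frac1{\Pi_n}\Big|\int u\,\Phi\,dt\Big|\le\frac C\nu,\qquad\frac1{\Pi_n}\int u^2|\Phi|\,dt\le\frac C\nu .$$
In the second estimate, the Gaussian term of (2) contributes zero by symmetry. We conclude that, pointwise,
$$|B_n^{\rm in}f-G_{\lambda_n}f|\le\frac{C\,G_\triangle f}{\min(n,d)} .$$
Theorem 1(ii) gives the required bound for the supremum over $n\ge n_*$.

**The outer arcs.** By (4),
$$|B_n^{\rm out}f|\le C\sqrt\nu\,R^k\int_{O_\lambda}|K_{\lambda,t}f|\,dt .$$

Suppose first that $\lambda(n)<1$. Then $\nu\asymp n$ and $R^k\le2$. The operator $K_{\lambda,t}$ has norm at most $1$ on $\ell^1$ and $w(\lambda,t)^d$ on $\ell^2$. By interpolation and Lemma 2(ii), its norm on $\ell^p$ is at most $e^{-cn}$ for $t\in O_\lambda$. These values of $n$ contribute at most
$$C\sum_{n\ge n_*}\sqrt n\,e^{-cn}\|f\|_p\le\frac C{n_*}\|f\|_p .$$

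If $\lambda(n)\ge1$, then $\nu=d$. By Proposition 4, the supremum over all such $n$ has norm at most $C\sqrt d\,e^{-cd}\|f\|_p\le Cd^{-1}\|f\|_p$. This completes the proof. ∎
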